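# Exceptional collections on all fake projective planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Galkin, Katzarkov, Mellit and Shinder in dimension two. More generally, each of the 100 fake projective planes carries an exceptional collection $\mathcal O,-L,-2L$. The main step is an acyclicity theorem for compact quotients of Drinfeld's symmetric space, valid in every dimension. It also proves the conjecture for two fake projective fourfolds.

## 1. Introduction

A *fake projective space* is a smooth complex projective variety of general type with the Betti numbers of $\mathbb P^n$. There are exactly 100 fake projective planes, in 50 complex conjugate pairs [PY1, CS]. We write line bundles additively, and call one *acyclic* if all its cohomology vanishes.

**Conjecture** ([GKMS], Conjecture 3.1 of the arXiv version). *Let $X$ be an $n$-dimensional fake projective space with $K_X$ divisible by $n+1$. Then for some $L$ with $(n+1)L=K_X$, the sequence $\mathcal O,-L,\dots,-nL$ is an exceptional collection.*

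Equivalently, $L,2L,\dots,nL$ are acyclic. For planes this amounts to $H^0(X,2L)=0$, which lies outside the range of Kodaira vanishing.

**Previous results.** The conjecture was known for:

* the three pairs of planes with 21 automorphisms [GKMS];
* the six pairs with at least 9 automorphisms (Keum [K]; see also [GKS]);
* the three planes with a 2-adic uniformization by a torsion-free group (Fakhruddin [F]);
* fifteen pairs with nontrivial automorphisms, including the six above (Lai–Yeung [LY]).

Together these cover at most 18 of the 50 pairs. I know of no previous case with $n>2$.

**Theorem A.** *Every fake projective plane $X$ has an ample line bundle $L$ with $L^2=1$ such that $\mathcal O,-L,-2L$ is an exceptional collection. If $K_X$ is divisible by 3, then $L$ can be chosen with $3L=K_X$. In particular, the Conjecture holds for $n=2$.*

**Theorem B.** *The Conjecture holds for the two arithmetic fake projective fourfolds of Prasad–Yeung [PY2] whose division algebra has local invariants $\pm1/5$.*

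I do not treat their other two fourfolds, with invariants $\pm2/5$.

**Corollary.** *The derived category of every fake projective plane contains a nonzero admissible subcategory with zero Hochschild homology.*

Indeed, the orthogonal to the collection has zero Hochschild homology by additivity [Ku]. If it were zero, $L$ would generate $\operatorname{Pic}X$. But $\operatorname{Pic}X$ always has nonzero torsion [PY1, CS].

**Method.** Borisov and Keum [BK] compute linear systems on a fake plane by passing to quotients and étale covers, where the sections split into characters. They certify vanishing by reducing modulo a prime. We use the first idea for three pairs; our main step resembles the second.

Their reduction is at a good prime and needs equations. We reduce at the prime where the division algebra ramifies. There a suitable cover degenerates to a union of blown-up projective spaces, and no equations are needed (§§2–3). This handles 32 of the 35 pairs not covered by [LY]. Character decompositions on étale covers handle the other three (§§4–5), in one case by comparison with the Borisov–Keum plane itself.

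Degeneration at 2, and the construction of $L$ by lifting a $p$-adic lattice, appear in [F] for three planes. Integral structures on automorphic line bundles in dimension one were studied in [GK]. We rely on the classification [PY1, CS], on group-theoretic data from [BJL, S], and on [LY] for the fifteen pairs treated there. No new computer calculation is used.

## 2. Acyclicity on quotients of Drinfeld's space

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\pi$ and residue field $\mathbb F_q$. Put $m=n+1$ and $V=F^m$. Drinfeld's space $\Omega$ is the complement of all $F$-rational hyperplanes in $\mathbb P(V)=\operatorname{Proj}\operatorname{Sym}V$.

Let $\Gamma\subset PGL_m(F)$ be discrete and cocompact, acting freely on $\Omega(\mathbb C_p)$. Then $X_\Gamma=\Gamma\backslash\Omega_{\mathbb C_p}$ is a smooth projective variety. A *good lift* is a homomorphism $s:\Gamma\to GL_m(\mathbb C_p)$ lifting the inclusion, such that $\det s$ has finite order. It descends $\mathcal O(-1)$ to a line bundle $L_s$ on $X_\Gamma$. The class $mL_s-K_{X_\Gamma}$ is torsion, and is zero if $\det s=1$.

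**Theorem 2.1.** *For every good lift $s$ and $1\le j\le n$, the line bundle $jL_s$ is acyclic.*

We use the standard regular semistable formal model $\widehat\Omega$ of $\Omega$, which has the following properties [M; I, §§4, 6].

* The components $B_x$ of the special fibre are indexed by homothety classes $x=[\Lambda]$ of lattices in $V$. For $y\ne x$, the component $B_y$ meets $B_x$ exactly when $y=[\Lambda']$ with $\pi\Lambda\subsetneq\Lambda'\subsetneq\Lambda$.
* The inclusion of $\Omega$ extends to a morphism $p_\Lambda:\widehat\Omega\to\mathbb P(\Lambda)$. Its restriction $b:B_x\to\mathbb P^n_{\mathbb F_q}$ blows up all rational points, then the strict transforms of all rational lines, and so on.
* If $W=\Lambda'/\pi\Lambda$ has dimension $c$, then $D_W=B_x\cap B_y$ is the divisor lying over the codimension $c$ subspace $\{W=0\}$.

Let $\nu_x$ be the order of vanishing along $B_x$. Then $\nu_x(\pi)=1$, and $\nu_x(e/e')=0$ for $e,e'\in\Lambda\setminus\pi\Lambda$.

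*Proof.* **Step 1: passing to a cover.** In characteristic zero, a line bundle is acyclic if its pullback to a finite étale cover is. So we may shrink $\Gamma$ to a subgroup of finite index.

Since $F^\times/F^{\times m}$ is finite, we may assume that $\Gamma$ lies in the image of $SL_m(F)$ and that $\det s=1$. Then $s(\Gamma)\subset\mu_m(\mathbb C_p)\,SL_m(F)$. Shrinking again, we may assume that $s$ identifies $\Gamma$ with a torsion-free subgroup of $SL_m(F)$. The quotient $\mathfrak X=\Gamma\backslash\widehat\Omega$ is then a projective formal scheme [M].

**Step 2: a filtration.** Fix a lattice $\Lambda_0$ and put $\iota(g\Lambda_0)=\operatorname{ord}_\pi\det g$. The *type* of $x=[\Lambda]$ is the residue $\tau(x)\in\{0,\dots,m-1\}$ of $\iota(\Lambda)$ modulo $m$. Distinct components of the same type are disjoint. For a local section $f$ of $\mathcal O(-j)$, put
$$u_x(f)=\nu_x(fe^j)-\frac{j\,\iota(\Lambda)}m,\qquad e\in\Lambda\setminus\pi\Lambda .$$
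This is independent of $e$ and of the representative $\Lambda$ of $x$.

Put $\varepsilon_x=\tau(x)/m^2$. For $t\in\mathbb R$, define a sheaf on $\widehat\Omega$ by
$$\mathcal F^t=\{f:\ u_x(f)\ge t+\varepsilon_x\ \text{ along every }B_x\}.$$
It is a twist of $p_{\Lambda_0}^*\mathcal O(-j)$ by a locally finite vertical divisor, so it is invertible. It is $SL_m(F)$-equivariant, and $\mathcal F^{t+1}=\pi\mathcal F^t$.

The filtration jumps along $B_x$ exactly when
$$t+\varepsilon_x\in -j\tau(x)/m+\mathbb Z .$$
This condition depends only on $\tau(x)$. For a given $t$ it holds for at most one type, because the $\varepsilon_x$ of different types are distinct modulo $\frac1m\mathbb Z$. Hence each graded piece of $\mathcal F^0/\pi\mathcal F^0$ has the form $\bigoplus_{\tau(x)=i}\mathcal F^t|_{B_x}$, where $t$ is a jump for type $i$.

**Step 3: the graded pieces.** Let $t$ be a jump for $x=[\Lambda]$, and write $t+\varepsilon_x=r-j\iota(\Lambda)/m$ with $r\in\mathbb Z$. Then
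$$\mathcal F^t=\pi^r p_\Lambda^*\mathcal O(-j)\Big(\sum_y a_yB_y\Big),\qquad a_x=0 .$$
For a neighbour $y=[\Lambda']$, choose a basis $e_1,\dots,e_m$ of $\Lambda$ with
$$\Lambda'=\langle e_1,\dots,e_c,\pi e_{c+1},\dots,\pi e_m\rangle .$$
Since $\nu_y(e_i/e_m)\ge0$ for all $i$, the section $f_0=\pi^re_m^{-j}$ generates $\pi^rp_\Lambda^*\mathcal O(-j)$ at the generic point of $B_y$. Using $\pi e_m\in\Lambda'\setminus\pi\Lambda'$ and $\iota(\Lambda')=\iota(\Lambda)+m-c$, we find
$$u_y(f_0)=r+j-\frac{j(\iota(\Lambda)+m-c)}m=t+\varepsilon_x+\frac{jc}m .$$
Therefore $a_y=\lfloor jc/m+\varepsilon_x-\varepsilon_y\rfloor$. Now $1/m\le jc/m\le c-1/m$ and $|\varepsilon_x-\varepsilon_y|<1/m$. It follows that
$$\mathcal F^t|_{B_x}\cong b^*\mathcal O(-j)\Big(\sum_W a_WD_W\Big),\qquad 0\le a_W\le\dim W-1 .$$

**Step 4: vanishing.** If $\beta$ blows up a smooth centre of codimension $c$ in a smooth variety, with exceptional divisor $E$, then $R\beta_*\mathcal O(aE)=\mathcal O$ for $0\le a\le c-1$.

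In the tower defining $b$, no centre is contained in an earlier exceptional divisor. So for $\dim W\ge2$, the divisor $D_W$ is the total transform of the corresponding exceptional divisor. For $\dim W=1$ we have $a_W=0$. Descending the tower with the projection formula gives
$$H^*(B_x,\mathcal F^t|_{B_x})=H^*(\mathbb P^n_{\mathbb F_q},\mathcal O(-j))=0 .$$

The group $\Gamma$ permutes the components of each type freely, with finitely many orbits. So on $\mathfrak X$ the sheaf $\mathcal F^0/\pi\mathcal F^0$ has a finite filtration with acyclic quotients. Thus $\pi$ acts bijectively on the finitely generated modules $H^i(\mathfrak X,\mathcal F^0)$, and they vanish. Inverting $\pi$ and applying GAGA proves the theorem. ∎

## 3. Ball quotients of Drinfeld type

Let $m\ge3$ be odd. Let $\ell$ be a totally imaginary quadratic extension of a totally real field $k$, and let $\ell^1$ be its group of elements of norm one. Let $D$ be a central division algebra of degree $m$ over $\ell$, with an involution of the second kind. Write $U$, $SU$ and $G$ for the unitary, special unitary and adjoint groups. We assume:

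* $G$ is $PU(m-1,1)$ at one real place and is compact at the others;
* a place $v_0$ of $k$, of residue characteristic $p$, splits as $w\bar w$ in $\ell$, and $\operatorname{inv}_wD=1/m$.

Put $F=\ell_w$, and let $\mathbb B$ be the complex ball of dimension $m-1$.

If a unitary similitude $g$ has multiplier $\lambda$, then $\lambda^m=N_{\ell/k}(\operatorname{Nrd}g)$. As $m$ is odd, $\lambda$ is a norm. Hence $G(k)=U(k)/\ell^1$, and likewise over each completion. The reduced norm induces a homomorphism
$$\delta:G(k)\to\ell^1/(\ell^1)^m\subset\ell^\times/\ell^{\times m},$$
whose kernel is the image of $SU(k)$.

**Definition.** A group $\Pi\subset G(k)$ is *of Drinfeld type* if $\Pi=G(k)\cap S$ for a compact open subgroup $S\subset G(\mathbb A_f^{v_0})$. Thus $\Pi$ is defined by congruence conditions away from $v_0$.

**Lemma 3.1.** *If $\bar\Gamma$ is of Drinfeld type, so is every subgroup of $\bar\Gamma$ containing $\bar\Gamma\cap\ker\delta$.*

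*Proof.* The group $\delta(\bar\Gamma)$ is finite. By Chebotarev's theorem it injects into a finite product of groups $(\ell\otimes k_v)^\times/(\ell\otimes k_v)^{\times m}$ with $v\neq v_0$. So conditions on $\delta$ are congruence conditions at these places. ∎

**Proposition 3.2.** *Let $\Pi$ be torsion-free of Drinfeld type, and let $X=\Pi\backslash\mathbb B$.*

(a) *If $\mu_m(F)=1$, there is a line bundle $L$ with $mL=K_X$ such that $L,\dots,(m-1)L$ are acyclic.*

(b) *Suppose $m=3$ and $\mu_3\subset\ell$. Suppose $\Pi$ fixes a non-hyperspecial vertex of the building at an inert place $u$ with residue field $\mathbb F_2$. Then there is $L$ with $3L-K_X$ torsion such that $L$ and $2L$ are acyclic.*

*Proof.* We use Varshavsky's uniformization theorem [V, Main Theorem (a)], divided by the action of the centre and of the group at $v_0$. It concerns the inner form $G'$, with unitary group $U'$, that is compact at all real places, equals $PGL_m(F)$ at $v_0$, and agrees with $G$ at all other finite places. Identify $\mathbb C$ with $\mathbb C_p$ by a field isomorphism inducing $w$ on $\ell$. The theorem gives isomorphisms of projective varieties
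$$G(k)\backslash\big(\mathbb B\times G(\mathbb A_f^{v_0})/S\big)\ \cong\ G'(k)\backslash\big(\Omega_{\mathbb C_p}\times G(\mathbb A_f^{v_0})/S\big),$$
compatible with change of $S$ and with the action of $G(\mathbb A_f^{v_0})$.

Thus $X\cong\Gamma\backslash\Omega_{\mathbb C_p}$, where $\Gamma=G'(k)\cap aSa^{-1}$ for some $a$. To see that $\Gamma$ acts freely, choose a small normal open subgroup $S_0\subset S$. Since $\Pi$ is torsion-free, $S/S_0$ acts freely on the part of the level $S_0$ variety lying over $X$. The stabilizer in $\Gamma$ of a point of $\Omega$ injects into a stabilizer for this action, so it is trivial.

By Theorem 2.1, it remains to find suitable good lifts.

(a) The rule $c(z^m)=z$ defines a homomorphism on $F^{\times m}$. Extend it to $c:F^\times\to\mathbb C_p^\times$, using divisibility of the target. Then $s(g)=g/c(\det g)$ is trivial on scalars and has determinant 1.

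(b) The group $\Gamma$ also fixes a non-hyperspecial vertex at $u$. The stabilizer of that vertex in $U'(k_u)$ has reductive quotient $U_2(\mathbb F_2)\times U_1(\mathbb F_2)$. The second factor gives a character $\psi$, with values in $\mathbb F_4^\times$, of the preimage of $\Gamma$ in $U'(k)$. This character is bijective on the scalars $\mu_3$. So $\ker\psi$ surjects onto $\Gamma$, with kernel a subgroup $Z\subset\ell^1$ of index 3 without 3-torsion.

Choose a homomorphism $c:\ell^1\to\mathbb C_p^\times$ with $c(z^3)=z$ for $z\in Z$. Then $g\mapsto g/c(\det g)$ on $\ker\psi$ descends to a lift $s$ of $\Gamma$. Every $d\in\ell^1$ has $d^3\in Z$, so $c(d)^9=d^3$. Hence $(\det s)^3=1$. ∎

**Proof of Theorem B.** In [PY2, §5] one has $k=\mathbb Q$, $\ell=\mathbb Q(\sqrt{-7})$ and $m=5$, and $D$ is ramified above 2. The fundamental groups are principal arithmetic subgroups $SU(\mathbb Q)\cap\prod P_v$, with $P_v$ parahoric and $P_2=SU(\mathbb Q_2)$. When the invariants are $\pm1/5$, these groups are of Drinfeld type by Lemma 3.1. Since $\mu_5(\mathbb Q_2)=1$, Proposition 3.2(a) applies. ∎

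## 4. A companion of the Borisov–Keum plane

Let $X$ be a fake projective plane. Then $\operatorname{Pic}X$ is generated modulo torsion by an ample class $H$ with $H^2=1$ and $K_X\equiv3H$. Its torsion subgroup is dual to $H_1(X,\mathbb Z)$. If $M\equiv dH$, then $\chi(M)=(d-1)(d-2)/2$. Kodaira vanishing gives $h^0(M)=3$ for $d=4$.

Nonzero finite-dimensional spaces of rational functions on an irreducible complex variety satisfy Hopf's inequality
$$\dim(U\cdot U')\ge\dim U+\dim U'-1 .$$
We get two standard facts [GKMS].

1. If $M\equiv2H$, then $h^0(M)\le2$.
2. If $3L=K_X$ and $h^0(2L)=0$, then $L$ and $2L$ are acyclic. This follows from Serre duality and $\chi(L)=\chi(2L)=0$.

We use the names of [CS] for individual planes.

**Proposition 4.1.** *The plane $X=(a=7,p=2,\emptyset,D_3X_7)$ has a line bundle $L$ with $3L=K_X$ and $h^0(2L)=0$.*

*Proof.* Let $Y=(a=7,p=2,\emptyset,D_32_7)$ be the plane of [BK]. By [BJL, §2], $X$ and $Y$ have a common étale cover $Z$, acted on by a group
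$$(\langle t_1,t_2\rangle\times\langle t_3\rangle)\rtimes\langle t_4\rangle .$$
Here $t_1,t_2,t_3,t_4$ have orders $2,7,7,3$, and
$$t_1t_2t_1^{-1}=t_2^{-1},\qquad t_4t_1=t_1t_4,\qquad t_4t_2t_4^{-1}=t_2^4,\qquad t_4t_3t_4^{-1}=t_3^2 .$$
Moreover $Y=Z/\langle t_1,t_2\rangle$, $X=Z/\langle t_1,t_3\rangle$ and $\operatorname{Aut}Y=\langle t_3,t_4\rangle$.

Since $H_1(Y,\mathbb Z)=(\mathbb Z/2)^4$, the class $K_Y$ has a unique cube root $L_Y$. By [GKMS], $h^0(2L_Y)=0$. The Sylow subgroups of $\operatorname{Aut}Y$ are cyclic, so $L_Y$ can be linearized. The isomorphism $3L_Y\cong K_Y$ is equivariant up to a character, which is trivial on the commutator $t_3$. So the pullback $L_Z$ is linearized for the whole group, and descends to $L$ on $X$ with $3L=K_X$.

Decompose $H^0(Z,2L_Z)^{t_3}=\bigoplus_{i\in\mathbb Z/7}U_i$ into eigenspaces of $t_2$. The elements $t_1$ and $t_4$ permute $U_1,\dots,U_6$ transitively, and $t_1U_i=U_{-i}$. Also $U_0^{t_1}\subset H^0(Y,2L_Y)=0$. Taking $t_1$-invariants gives $h^0(X,2L)=3\dim U_1$. By fact 1, this is zero. ∎

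## 5. Nine torsion twists cannot all be effective

**Proposition 5.1.** *Let $X$ be a fake projective plane, let $T\cong(\mathbb Z/3)^2$ be a subgroup of $\operatorname{Pic}X$, and let $M\equiv2H$. Then $h^0(M+a)=0$ for some $a\in T$.*

*Proof.* Suppose there is $0\ne x_a\in H^0(M+a)$ for every $a\in T$. Let $Z\to X$ be the étale cover defined by $T$, with Galois group $A\cong(\mathbb Z/3)^2$. The decomposition $H^0(Z,2M)=\bigoplus_aH^0(X,2M+a)$ shows that

$$\text{every character of }A\text{ occurs exactly three times in }H^0(Z,2M).\tag{1}$$

The $x_a$ span a copy $V\subset H^0(Z,M)$ of the regular representation. Let $S\subset\mathbb P^8$ be the closure of the image of $Z$ under $V$. The group $A$ acts faithfully on $S$.

**Step 1: $S$ is a rational surface of small degree.** There is no equivariant dominant rational map from $Z$ to a smooth curve of positive genus. Such a map would be a morphism and would induce a fibration of $X$, which has Picard number 1. Since $A$ does not embed in $PGL_2(\mathbb C)$, it follows that $S$ is a surface.

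Let $d=\deg S$. Taking two general hyperplane sections, and using Castelnuovo's bound for points in general position in $\mathbb P^6$, gives
$$27\ge\dim(V\cdot V)\ge9+8+\min(d,13).$$
So $d\le10$.

Let $S'$ be the minimal resolution of the normalization of $S$. Write $K$ for its canonical class and $E$ for the hyperplane class. A general hyperplane section $C$ is smooth and irreducible, say of genus $g$. Since $h^0(E|_C)\ge8$, Clifford's theorem shows that $E|_C$ is nonspecial, so $d\ge g+7$.

Then $K\cdot E=2g-2-d<0$, so $S'$ is birationally ruled. An Albanese pencil is excluded by the remark above, so $S'$ is rational. Pullback embeds $H^0(S',2E)$ in $H^0(Z,2M)$, and $h^2(2E)=0$. Hence $27\ge\chi(2E)=3d-2g+3$, and
$$(g,d)\in\{(0,7),(0,8),(1,8),(2,9),(3,10)\}.$$

**Step 2: adjunction.** We show that one of the following holds.

* (I) $S$ has an $A$-invariant pencil of lines or conics.
* (II) $S$ is equivariantly birational to $\mathbb P^2$, with $A$ acting linearly and $V$ a system of quartics.

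If $g=0$, then $|E|$ maps $S'$ birationally onto a surface of minimal degree $d\ge7$. This is a rational normal scroll, possibly a cone. Its unique ruling gives (I).

If $g\ge1$, rationality gives $h^0(K+E)=g$.

Suppose $g=1$. Then $K+E$ is effective and $E\cdot(K+E)=0$, so it is supported on exceptional curves. Minimality of the resolution gives $(K+E)^2=K\cdot(K+E)\ge0$, whence $K+E=0$. So $-K$ is nef and $K^2=8$, and $S'$ is a Hirzebruch surface $\mathbf F_0$, $\mathbf F_1$ or $\mathbf F_2$. Its rulings are invariant because $|A|$ is odd, and (I) holds.

Suppose $g\ge2$. Let $N$ be the moving part of $|K+E|$, so that $E\cdot N\le2g-2$. If $|N|$ is composed with a pencil $|\Phi|$, then $N\sim(g-1)\Phi$. So $E\cdot\Phi\le2$, and (I) holds. Otherwise $g=3$, and the Hodge index theorem gives $0<10N^2\le16$. Thus $N^2=1$, and $|N|$ defines a birational morphism to $\mathbb P^2$. The group $A$ acts linearly on $H^0(K+E)$. The image of $C$ has geometric genus 3 and degree at most 4, so it is a quartic. This is (II).

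**Step 3: (I) is impossible.** Some $\sigma\ne1$ in $A$ acts trivially on the base $\mathbb P^1$ of the pencil. Let $\kappa\subset\mathbb C(S)$ be the function field of this base. Divide by $x_0$ to regard $V$ as a subspace of $\mathbb C(S)$. It is the sum of three $\sigma$-eigenspaces $V_0,V_1,V_2$, each of dimension 3.

The $\kappa$-span of $V$ has dimension at most 3, and $\sigma$ is $\kappa$-linear. Hence $V_i\subset\kappa e_i$ for $\kappa$-independent elements $e_0,e_1,e_2$, and the generic member of the pencil is a conic. The $e_i$ then satisfy only one quadratic relation over $\kappa$. So for some ordering $\{i,j,l\}=\{0,1,2\}$, the elements $e_i^2$ and $e_je_l$ are $\kappa$-independent.

By Hopf's inequality, $V_iV_i\oplus V_jV_l$ has dimension at least 10. But $2i\equiv j+l\pmod 3$, so it lies in a single $\sigma$-eigenspace of $H^0(Z,2M)$. That eigenspace has dimension 9 by (1), a contradiction.

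**Step 4: (II) is impossible.** In suitable coordinates $x,y,z$, the group $A$ is the 3-torsion of the diagonal torus of $PGL_3$. Put $\xi=x^3$, $\eta=y^3$, $\zeta=z^3$. Since $V$ contains each character once, the $x_a$ are, up to scalars,
$$x^2y^2,\ y^2z^2,\ z^2x^2,\ x^2yz,\ xy^2z,\ xyz^2,\ xP,\ yQ,\ zR,$$
where $P,Q,R$ are nonzero linear forms in $\xi,\eta,\zeta$.

One eigenspace of $V\cdot V$ contains $yz$ times each of
$$\xi\eta,\quad\eta\zeta,\quad\zeta\xi,\quad\xi P,\quad QR .$$
By (1), the last two lie in the span of the first three. So $\xi$ does not occur in $P$, and no variable occurs in both $Q$ and $R$. The same holds after permuting the coordinates. After possibly exchanging $y$ and $z$, the last three generators are therefore $xy^3$, $yz^3$, $zx^3$.

A curve of class $2H$ on $X$ has multiplicities at most 2. So every ratio $x_a/x_b$ has order between $-2$ and $2$ along every prime divisor of $Z$. Choose a prime divisor along which $x/y$ vanishes. The squares of $x/y$, $y/z$, $z/x$ are ratios $x_a/x_b$, so these three functions have orders in $\{-1,0,1\}$.

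Thus two of the coordinates have equal order, and the third differs from them by 1. That third coordinate occurs with exponent 3 in one $x_a$ and with exponent 0 in another. Their ratio has order $\pm3$, a contradiction. ∎

## 6. Proof of Theorem A

### 6.1. The classification

We recall the following from [PY1, CS]; see also [LY, S]. Each fake plane is $\Pi\backslash\mathbb B$ for data as in §3 with $m=3$, where $D$ is ramified only above $v_0$. The group $\Pi$ has index $N\in\{1,3,9,21\}$ in the stabilizer $\bar\Gamma\subset G(k)$ of a family of parahoric subgroups $P_v\subset SU(k_v)$.

At split places $v\ne v_0$ the $P_v$ are hyperspecial. There is no condition at $v_0$, so **$\bar\Gamma$ is of Drinfeld type**.

The labels $a=1,2,7,15,23$ mean $k=\mathbb Q$ and $\ell=\mathbb Q(\sqrt{-a})$, with $p=5,3,2,2,2$ respectively. The other fields we need are:

* $\mathcal C_{10}$: $k=\mathbb Q(\sqrt2)$, with $p=2$;
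* $\mathcal C_{18}$: $k=\mathbb Q(\sqrt6)$ and $\ell=k(\sqrt{-3})$, with $p=3$;
* $\mathcal C_{20}$: $k=\mathbb Q(\sqrt7)$ and $\ell=k(\sqrt{-7})$, with $p=2$.

The Main Theorem of [LY] proves Theorem A for fifteen pairs. These are the six with $|\operatorname{Aut}|\ge9$, the six in the classes $(a=15,\{3\})$ and $(a=15,\{3,5\})$, and the three in $(\mathcal C_2,\emptyset)$ with $|\operatorname{Aut}|=3$. The other 35 pairs are as follows, with $p$ omitted from the names.

| Row | Classes or planes | Data | Pairs |
|---|---|---|---|
| 1 | $(a=1,\{2I\})$, $(a=2,\{2I\})$, $(a=7,\{5\})$, $(a=7,\{5,7\})$, $(a=23,\emptyset)$, $(a=23,\{23\})$, $(\mathcal C_{18},\{2I\})$ | $N=1$ | 7 |
| 2 | the plane $D_3$ in $(a=1,\emptyset)$, $(a=1,\{2\})$, $(a=2,\emptyset)$, $(a=2,\{2\})$, in both $\mathcal C_{10}$ classes, and in the six classes of row 4 | $N=3$, $\Pi$ normal, $H_1$ without 3-torsion | 12 |
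| 3 | $(\mathcal C_{18},\{2\})$ | $N=3$, $\Pi$ normal, $H_1$ of 3-rank one | 3 |
| 4 | the second of the two planes in each of $(a=7,\{3\})$, $(a=7,\{3,7\})$, $(a=15,\emptyset)$, $(a=15,\{5\})$, $(\mathcal C_{20},\{3+\})$, $(\mathcal C_{20},\{3-\})$ | $N=3$, $\Pi$ not normal | 6 |
| 5 | the planes in $(a=7,\emptyset)$ and $(a=7,\{7\})$ other than $D_32_7$ and $D_3X_7$ | $N=21$ | 4 |
| 6 | $(a=7,\emptyset,D_3X_7)$ | see §4 | 1 |
| 7 | $(\mathcal C_2,\emptyset,d_3X_3')$, $(\mathcal C_2,\emptyset,X_9)$ | $H_1=\mathbb Z/3\times\mathbb Z/6$ [S, Table 1] | 2 |

The class $K_X$ is divisible by 3 except for the four $\mathcal C_{18}$ pairs in rows 1 and 3 [LY, Lemma 1].

**Proposition 6.1.** *The groups in rows 1–5 are of Drinfeld type.*

We prove this after two lemmas. From now on $\ker\delta$ means the kernel in $\bar\Gamma$.

### 6.2. Determinants and reduction

**Lemma 6.2.**

(a) *An element of order 3 in $G(k)$ lifts to $g\in U(k)$ with characteristic polynomial $t^3-z$, where $z=\operatorname{Nrd}g$ is not a cube. In particular $\delta(g)\ne1$.*

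(b) *The group $\delta(\bar\Gamma)$ contains the class of every $z\in\ell^1$ that is a unit outside $v_0$.*

(c) *For $a=7$ and for $\mathcal C_{20}$, the group $\delta(\bar\Gamma)$ has order 3 and is generated by $z_0=(-3+\sqrt{-7})/4$. The same holds for $a=15$ with $z_0=(1+\sqrt{-15})/4$.*

*Proof.* (a) Any lift satisfies $g^3=z\in\ell^1$. The field $\ell(g)\subset D$ is cubic over $\ell$, so $t^3-z$ is irreducible.

(b) By the Hasse principle for the simply connected group $SU$, there is $g\in U(k)$ with $\operatorname{Nrd}g=z$. For each $v$, choose $h_v\in U(k_v)$ of determinant $z$ stabilizing $P_v$. We take $h_v=g$ at $v_0$ and at almost all places, and a diagonal element at the remaining places. Strong approximation gives $\gamma\in SU(k)$ with $\gamma g\in P_vh_v$ for all $v$. Then $\gamma g$ defines the required element of $\bar\Gamma$.

(c) The element $z_0$ is a unit outside $v_0$, and $\operatorname{ord}_wz_0$ is prime to 3. Let $z$ be the reduced norm of a lift of an element of $\bar\Gamma$. Its valuations outside $v_0$ are divisible by 3. So for some $i$, all valuations of $y=zz_0^{-i}$ are divisible by 3.

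The class number of $\ell$ is prime to 3, so $y=\epsilon t^3$ with $\epsilon$ a unit. Then $y^2=y/\bar y=(\epsilon/\bar\epsilon)(t/\bar t)^3$. Here $\epsilon/\bar\epsilon$ is a root of unity, of order prime to 3. Hence $y$ is a cube. Together with (b), this proves (c). ∎

In row 4, let $r=3$ and let $u$ be the place of $k$ over 3. For $\mathcal C_{20}$, take the one named in the class. In row 5, let $r=7$ and $u=7$. In both rows $k_u=\mathbb Q_r$, and $\ell_u$ is a quadratic field extension, with uniformizer $\varpi$ and $\operatorname{ord}_u\varpi=1$.

The group $P_u$ stabilizes a lattice $\Lambda\subset\ell_u^3$ with $\varpi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Let $\rho:\bar\Gamma\to\mathcal G$ be the projective action on the larger of the two pieces $\Lambda^\vee/\Lambda$ and $\Lambda/\varpi\Lambda^\vee$. There are three cases.

| Place and vertex | Larger piece | $\mathcal G$ |
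|---|---|---|
| inert, non-hyperspecial | hermitian, dimension 2 | $PGL_2(\mathbb F_r)$ |
| ramified, first type | orthogonal, dimension 3 | $PGL_2(\mathbb F_r)$ |
| ramified, second type | symplectic, dimension 2 | $PSL_2(\mathbb F_r)$ |

By strong approximation, $\rho(\ker\delta)=\mathcal G$. The preimage under $\rho$ of any subgroup is of Drinfeld type.

**Lemma 6.3.** *In the classes of rows 4 and 5, $\ker\rho$ is torsion-free.*

*Proof.* We first prove the following claim. *If $g\in U(k_u)$ stabilizes $\Lambda$, $g^r$ is scalar, and $\operatorname{ord}_u\det(g-1)=1$, then $\rho(g)\ne1$.*

Otherwise $g$ acts by a scalar on each nonzero piece. These scalars agree, because $g^r$ is scalar and the residue characteristic is $r$. They equal 1, because $\det(g-1)$ is not a unit. So $(g-1)^2\Lambda^\vee\subset\varpi\Lambda^\vee$. This forces $2\operatorname{ord}_u\det(g-1)\ge3$, a contradiction.

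A finite subgroup of $\bar\Gamma$ acts freely on $\bar\Gamma/\Pi$, so its order divides $N$. Three cases remain.

*Order 3, $r=3$.* Take $g$ and $z$ as in Lemma 6.2(a). By part (c), $z=z_0^{\pm1}t^3$ with $t\in\ell^1$. We have
$$z_0^4-1=z_0^2(z_0-\bar z_0)(z_0+\bar z_0).$$
This is $z_0^2$ times $-3\sqrt{-7}/4$ or $\sqrt{-15}/4$ respectively, so it has valuation 1 at $u$. Also $t^4\equiv1\bmod\varpi$, so $t^{12}\equiv1\bmod\varpi^2$. Thus $\det(g^4-1)=z^4-1$ has valuation 1, and the claim applies to $g^4$.

*Order 3, $r=7$.* The polynomial $t^3-z$ has distinct roots modulo $\varpi$. So $g$ is not scalar on a piece of dimension at least 2.

*Order 7, $r=7$.* A lift satisfies $g^7=z$ and $(\operatorname{Nrd}g)^7=z^3$, so $z$ is a seventh power in $\ell^1$. Rescale so that $g^7=1$. Then $\ell(g)=\mathbb Q(\zeta_7)$ and $\det(g-1)=\pm\sqrt{-7}$, and the claim applies. ∎

### 6.3. Proof of Proposition 6.1

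**Row 1.** Here $\Pi=\bar\Gamma$.

**Row 2.** Since $\chi(\mathcal O_X)=1$, the group $\bar\Gamma/\Pi$ cannot act freely on $X$. So $\bar\Gamma$ has an element of order 3, and $\delta(\bar\Gamma)\ne1$ by Lemma 6.2(a). As $H_1$ has no 3-torsion, $\delta(\Pi)=1$. Hence $\Pi=\ker\delta$, and Lemma 3.1 applies.

**Row 3.** The elements of $\ell^1$ that are units outside $v_0$ form a group $\mu(\ell)\times\mathbb Z$, and $\mu_3\subset\ell$. So Lemma 6.2(b) gives $|\delta(\bar\Gamma)|\ge9$. On the other hand $|\operatorname{Hom}(\bar\Gamma,\mathbb Z/3)|\le9$, because $\Pi$ is normal of index 3 and $H_1$ has 3-rank one. So every homomorphism $\bar\Gamma\to\mathbb Z/3$ factors through $\delta$. Hence $\Pi\supset\ker\delta$, and Lemma 3.1 applies.

**Rows 4 and 5.** We construct enough groups of Drinfeld type to exhaust these rows.

In row 4 the symplectic case does not occur. If it did, $\ker\delta$ would surject onto $PSL_2(\mathbb F_3)=A_4$, whereas by row 2 its abelianization has no 3-torsion. The two classes of row 5 correspond to the two types of vertex at 7. Define groups $\Pi'$ as follows.

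* In each of the eight classes, let $\Pi'$ be the preimage under $\rho$ of a Sylow 2-subgroup of $\mathcal G$.
* In the symplectic class of row 5, also take $\Pi'=\ker\delta\cap\rho^{-1}(\Sigma)$, where $\Sigma$ runs over the two conjugacy classes of subgroups $S_4\subset PSL_2(\mathbb F_7)$.

This gives six groups for row 4 and four for row 5. Each is of Drinfeld type and has index $N$. Each is torsion-free by Lemmas 6.3 and 6.2(a). Each quotient $\Pi'\backslash\mathbb B$ therefore has Euler number 3. It has $b_1=0$ by Rogawski's theorem on congruence subgroups [R, Theorem 15.3.1]. So it is a fake projective plane.

It remains to locate these planes in the list. The group $\rho(\Pi'\cap\ker\delta)$ fixes no point of $\mathbb P^1(\mathbb F_r)$, which is the set of neighbours of the vertex at $u$. At each $v\ne u$, strong approximation shows that the closure of $\Pi'$ contains the image of $P_v$. So $\Pi'$ determines the family $(P_v)$, and hence $\bar\Gamma$.

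By Mostow rigidity, $\Pi'$ therefore belongs to the class of $\bar\Gamma$. Moreover, any isomorphism from $\Pi'$ to another finite-index subgroup of $\bar\Gamma$ comes from a $k$-automorphism of $G$ preserving $\bar\Gamma$. This automorphism is inner, since $D\not\cong D^{\mathrm{op}}$ over $\ell$. As $\bar\Gamma$ is its own normalizer, the two subgroups are conjugate in $\bar\Gamma$.

In each class of row 4, $\Pi'$ is not normal, so it is the group listed in row 4.

In row 5, the three groups in the symplectic class have nonconjugate images under $\rho$. So our four groups are pairwise nonisomorphic. For each of them, the quotient of $\bar\Gamma$ by the normal core of $\Pi'$ surjects onto the nonsolvable group $\mathcal G$. For $D_32_7$ and $D_3X_7$ that quotient is solvable: it has order 21 in the first case, and is a quotient of the group of §4 in the second [BJL]. So our four groups are exactly those of row 5. ∎

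### 6.4. Conclusion

Theorem A is invariant under complex conjugation, so it suffices to treat one plane in each pair.

* **Rows 1–5, outside $\mathcal C_{18}$.** The field $F$ is one of $\mathbb Q_2$, $\mathbb Q_3$, $\mathbb Q_5$, $\mathbb Q_2(\sqrt2)$, $\mathbb Q_2(\sqrt7)$. None contains a primitive cube root of unity. Propositions 6.1 and 3.2(a) give $L$ with $3L=K_X$.
* **The four $\mathcal C_{18}$ pairs in rows 1 and 3.** The place over 2 is inert with residue field $\mathbb F_2$, and the labels $\{2\}$ and $\{2I\}$ say that $\bar\Gamma$ fixes a non-hyperspecial vertex there. Propositions 6.1 and 3.2(b) give $L\equiv H$. These are exactly the planes on which $K_X$ is not divisible by 3.
* **Row 6.** Apply Proposition 4.1 and fact 2 of §4.
* **Row 7.** Choose $L_0$ with $3L_0=K_X$, and let $T\cong(\mathbb Z/3)^2$ be the 3-torsion of $\operatorname{Pic}X$. Proposition 5.1 gives $a\in T$ with $h^0(2L_0+a)=0$. Then $L=L_0+2a$ satisfies $3L=K_X$ and $h^0(2L)=0$, and fact 2 applies.

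With the fifteen pairs of [LY], this covers all 50 pairs. ∎
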